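# Total variation convergence of β-ensembles to Sine$_\beta$ on all mesoscopic scales, with the optimal exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Valkó and Virág proved that the Gaussian β-ensemble converges weakly to Sine$_\beta$ whenever the number $N$ of eigenvalues between the observation point and the spectral edge tends to infinity. We prove that, on a window of $L$ mean spacings, the unfolded ensemble is within total variation distance $C(L/N)^a$ of Sine$_\beta$, for every $a<\min(1,2/\beta)$. This holds for all $\beta>0$, for regular one-cut analytic potentials, and uniformly up to the edge. The exponent $\min(1,2/\beta)$ cannot be increased for any $\beta$.

## 1. Results

Fix $\beta>0$. Let $\lambda_1<\dots<\lambda_n$ have density proportional to
$$\prod_{j<k}|\lambda_j-\lambda_k|^\beta\, e^{-\frac{\beta n}{2}\sum_k V(\lambda_k)} .$$
We make the assumptions (A1)–(A4) of [BMP]:

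- $V$ is real analytic.
- For some $x_0,c,C>0$ and all $x\ge x_0$, we have $V'(x)\ge c$ and $\sup_{x_0\le t\le x}V'(t)/t\le CV(x)$. The same holds for $V(-x)$.
- The equilibrium density is $\rho(t)=\rho_0(t)\sqrt{(t-E_-)(E_+-t)}$ on one interval $[E_-,E_+]$, where $\rho_0$ is analytic and positive.
- The function $V/2-\int\log|\cdot-t|\,\rho(t)\,dt$ attains its minimum only on $[E_-,E_+]$.

The Gaussian ensemble is the case $V(x)=x^2/2$. For $E\in(E_-,E_+)$ put
$$\kappa=\min(E-E_-,E_+-E),\qquad N=n\kappa^{3/2},\qquad U(\lambda)=n\int_E^\lambda\rho .$$
Thus $N$ is comparable to the number of eigenvalues that $\rho$ predicts between $E$ and the nearest edge. The unfolded and the linearly rescaled processes are
$$X_{n,E}=\sum_k\delta_{U(\lambda_k)},\qquad X^{\rm lin}_{n,E}=\sum_k\delta_{n\rho(E)(\lambda_k-E)} .$$
We normalize the stationary process Sine$_\beta$ to have intensity one. The total variation distance on a window is
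$$d_L(X,X')=\sup|\mathbb Ef(X)-\mathbb Ef(X')|,$$
where $f$ ranges over Borel functions of the points in $(-L,L)$ with $|f|\le1$.

### Previous results

The main theorem of Valkó and Virág [VV1] says that $X^{\rm lin}_{n,E}\Rightarrow{\rm Sine}_\beta$ for the Gaussian ensemble whenever $N\to\infty$. It has been extended in several directions.

*General potentials.* Bulk universality at a fixed distance from the edges was proved in [BEY, S, BFG, EY, LSY]. Some of these papers give polynomial errors for smooth observables, in a comparison with a finite Gaussian ensemble. At energies between the bulk and the edge, [BMP] proved tightness.

*Stronger qualitative statements.* Lambert and Paquette [LP] proved convergence of ratios of Gaussian characteristic polynomials in the whole range $N\to\infty$. Convergence for bounded measurable observables of a fixed window was proved in [DHLM] for the circular ensemble, and by Chabredier and Leblé [CL] in the Gaussian bulk. The papers [A, CL], and [BH] for rational $\beta$, characterize Sine$_\beta$ by DLR or loop equations.

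*Rates.* Valkó and Virág [VV2] coupled the circular ensemble with Sine$_\beta$ so that points in a growing window are close. For $\beta=2$ there are bounds for counting statistics [MM, C]. For even $\beta$, Desrosiers and Forrester [DF] found an oscillating term of order $n^{-2/\beta}$ in the Gaussian one-point density.

### New results

Let $\gamma=\min(1,2/\beta)$.

**Theorem 1.** For every $a\in(0,\gamma)$ there is $C=C(\beta,V,a)$ such that, for all $n$, all $E\in(E_-,E_+)$ and all $L\ge1$,
$$d_L(X_{n,E},{\rm Sine}_\beta)\le C(L/N)^a, \tag{1}$$
$$d_L(X^{\rm lin}_{n,E},{\rm Sine}_\beta)\le C(L/N)^a+CL^2/N. \tag{2}$$

**Theorem 2.** Let $V(x)=x^2/2$.

(i) For every $\beta>0$ there is $c>0$ such that, for all small $\varepsilon>0$,
$$\liminf_{n\to\infty} d_{\varepsilon n}(X_{n,0},{\rm Sine}_\beta)\ge c\,\varepsilon^{2/\beta}.$$

(ii) If $\beta\ne2$ and $a>1$, then $\sup_{|E|\le1}d_1(X_{n,E},{\rm Sine}_\beta)\ge n^{-a}$ for large $n$.

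Consequently, for every $\beta>0$, (1) fails for every $a>\gamma$.

Inequality (2) contains the theorem of [VV1]. By (1), whenever $L=o(N)$, the unfolded ensemble and Sine$_\beta$ can be coupled so that all their points in $(-L,L)$ *coincide* with probability tending to one. By Theorem 2(i), this fails for $L$ proportional to $N$.

To my knowledge, for general $\beta$ both the rate and the total variation approximation on all mesoscopic windows are new, even for the Gaussian ensemble. The endpoint $a=\gamma$ is not settled here.

### Inputs and method

The proof of Theorem 1 uses two random matrix results. The first is [VV1] at $E=0$, which identifies the limit. The second is the local law of Bourgade, Mody and Pain [BMP, Theorem 1.1]. It implies that, for some $\eta_0>0$ and every $q\ge1$,
$$\Big\|\sum_k\frac1{z-\lambda_k}-n\int\frac{\rho(t)\,dt}{z-t}\Big\|_{q}\le\frac{C_q}{|\operatorname{Im}z|}\qquad(\operatorname{Re}z\in[E_-,E_+],\ 0<|\operatorname{Im}z|\le\eta_0). \tag{3}$$
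Here $\|\cdot\|_q$ is the $L^q$ norm.

We first compare conditional laws of the ensemble with a translation covariant log-gas, using a logarithmic Sobolev inequality as in [BEY]. We then show that this gas forgets its boundary condition at rate $(L/K)^\gamma$ between two nearby scales $L<K$. Finally we iterate over scales.

Our use of loop equations follows [J, S, BFG]. Lemma 10 is a static analogue of the homogenization in [LSY]. Lemma 11 adapts the Mermin–Wagner and McBryan–Spencer idea [MS], a qualitative form of which is used in [CL].

## 2. The flat log-gas

Sums and integrals over the whole line are symmetric limits. Fix a smooth even function $\theta:\mathbb R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

Let $\mathcal A_L$ be the set of functions
$$f(X)=\mathsf F\Big(\int\phi_1\,dX,\dots,\int\phi_k\,dX\Big),$$
with $\phi_i\in C_c^\infty(-L,L)$, $\mathsf F$ smooth and $|\mathsf F|\le1$. By density in $L^1$, the supremum defining $d_L$ may be taken over $\mathcal A_L$. None of our constants depends on derivatives of $f$.

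A *configuration* is a strictly increasing sequence $x=(x_j)_{j\in\mathbb Z}$ with $\|x\|:=\sup_j|x_j-j|<\infty$. Put
$$h_x(t)=\max\{j:x_j\le t\}+\tfrac12-t,\qquad \nu_x=dh_x=\sum_j\delta_{x_j}-dt. \tag{4}$$
Then $|h_x|\le\|x\|+\frac12$.

For a configuration $y$ and an integer $K$, define a law $\mu^K_y$ on configurations as follows. We set $x_j=y_j$ for $|j|>K$. The *free* particles $y_{-K-1}<x_{-K}<\dots<x_K<y_{K+1}$ have density proportional to
$$\prod_{-K\le i<i'\le K}(x_{i'}-x_i)^\beta\prod_{|i|\le K}\ \prod_{|j|>K}\Big|\frac{y_j-x_i}{y_j-t_0}\Big|^\beta .$$
The choice of $t_0\in(y_{-K-1},y_{K+1})$ is immaterial. Write $P_Kf(y)=\int f\,d\mu_y^K$. We use three standard properties.

**(P1) Covariance and consistency.** The law $\mu^K_{y+s}$ is the translate of $\mu^K_y$ by $s$. If $x\sim\mu_y^K$ and $k\le K$, the conditional law of $x$ given $(x_j)_{|j|>k}$ is $\mu^k_x$. For $k\le K-1$, the same statement holds for the configuration $x^+_j=x_{j-1}+1$.

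**(P2) Monotonicity.** If $y\le y'$ coordinatewise, then $\mu_y^K$ and $\mu_{y'}^K$ have a coupling with $x\le x'$.

Indeed, $(t-s)_+^\beta$ is a log-concave function of $t-s$, hence log-supermodular in $(s,t)$. So the densities satisfy
$$p_{y'}(x\vee x')\,p_y(x\wedge x')\ge p_y(x)\,p_{y'}(x').$$
By the Holley–Preston theorem [KR], this inequality implies stochastic domination.

**(P3) Convexity.** Suppose $|y_j-j|\le K/2$ for $|j|>K$. The Hessian of minus the log-density is at least
$$\operatorname{diag}\Big(\beta\sum_{|j|>K}(x_i-y_j)^{-2}\Big)\ge c/K.$$
Apply the logarithmic Sobolev inequality for uniformly log-concave measures [BL], and then Pinsker's inequality. For any law $\mu'$ with a smooth positive density relative to $\mu=\mu^K_y$, this gives
$$\|\mu'-\mu\|_{\rm TV}^2\le CK\int\Big|\nabla\log\frac{d\mu'}{d\mu}\Big|^2d\mu'.$$

The *splice at $r$* of $y$ and $y'$ is the configuration equal to $y_j$ for $|j|\le r$, and to
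$$\max\big(y'_j,\ y_r+\tfrac{j-r}2\big)\ \text{ for }j>r,\qquad \min\big(y'_j,\ y_{-r}+\tfrac{j+r}2\big)\ \text{ for }j<-r.$$
If $\|y\|,\|y'\|\le B$, the splice has norm at most $B$ and equals $y'_j$ for $|j|> r+4B$.

Throughout the paper,
$$M=K^{1/1000},\qquad \omega_d=\frac{K}{d^{3/2}(K+d)^{3/2}} .$$
For a bounded sequence $b$ we write
$$B_\pm(d)=\sum_{e=1}^d b_{\pm(K+e)},\qquad \mathcal N(b)=\sum_\pm\sum_{d\ge1}\omega_d\,|B_\pm(d)| .$$

## 3. A β-ensemble is approximately flat

On a complex disc $|\lambda-E|\le c_0\kappa$, the function $\rho$ is holomorphic and $|\rho(\lambda)/\rho(E)-1|\le1/10$. Also $n\rho(E)\kappa\asymp N$. Hence $T=U^{-1}$ is holomorphic on a disc $|z|\le c_1N$, is real on the real axis, and satisfies $|T'/T'(0)-1|\le\frac12$ on the disc. We take $c_0$ so small that $c_0\kappa\le\eta_0$.

Let $R$ be any large even integer with $8R\le c_1N$. Constants below do not depend on $n,E,R$.

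Write $X=X_{n,E}$ and $\nu=X-dt$. For $|z|\le8R$ define
$$G(z)=T'(z)\Big[\sum_k\frac1{T(z)-\lambda_k}-n\int\frac{\rho(t)\,dt}{T(z)-t}\Big].$$
The equilibrium equation and the identity $n\rho(T)T'=1$ give
$$G(z)=T'(z)\Big[\sum_k\frac1{T(z)-\lambda_k}-\frac n2V'(T(z))\Big]+\mathrm i\pi\operatorname{sgn}\operatorname{Im}z. \tag{5}$$
So $\bar\partial G=\pi\nu$ as distributions. By (3), $\|G(z)\|_q\le C_q/|\operatorname{Im}z|$.

Let $\phi$ be smooth and supported in an interval $J\subset[-2R,2R]$. Test $\bar\partial G=\pi\nu$ against $(\phi(t)+\mathrm i\eta\phi'(t))\,\theta(2\eta/|J|)$, where $z=t+\mathrm i\eta$. This gives
$$\Big\|\int\phi\,d\nu\Big\|_q\le C_q\,|J|\int|\phi''|. \tag{6}$$
By approximation, (6) also holds for continuous piecewise linear $\phi$.

Let $h$ be a primitive of $\nu$, and let $h_I$ be its average over an interval $I$. For $I\subset J$ with $|J|\le2|I|$, apply (6) with $\phi'=1_I/|I|-1_J/|J|$. Chaining these bounds gives
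$$\|h_I-h_J\|_q\le C_q\big(1+\log(|J|/|I|)\big)\qquad(I\subset J\subset[-2R,2R]). \tag{7}$$

Fix $\varepsilon>0$ and an integer $K$ with $R^\varepsilon\le K\le R/10$. Constants may depend on $\varepsilon$. Label the points of $X$ increasingly, so that $x_{-K-1}$ is the first point in $[-K-1,\infty)$. Put $u_j=x_j-j$, and normalize $h$ as in (4). Define the events
$$\mathcal R=\{|u_j|\le M\text{ for }|j|\le 3R/2\},\qquad \mathcal R_{\rm ext}=\{|u_j|\le M\text{ for }K<|j|\le 3R/2\}.$$
They include the requirement that these points exist.

Since $h(t)+t$ is nondecreasing, $h_{[k-1,k]}-2\le h\le h_{[k+1,k+2]}+2$ on $[k,k+1]$. Also, the left limit of $h$ at $-K-1$ is $-\frac12$. So (7) with large $q$ and a union bound give
$$\mathbb P(\mathcal R^c)\le C/R. \tag{8}$$

Direct integration gives
$$\int_{x_k}^{x_l}h=-\tfrac12\sum_{j=k}^{l-1}(u_j+u_{j+1})-\tfrac12(u_l^2-u_k^2).$$
Therefore
$$\sum_{k<j\le l}u_j=-\int_k^lh+O(M^2). \tag{9}$$
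This holds on $\mathcal R$ for $-R-1\le k<l\le R$, and on $\mathcal R_{\rm ext}$ for $(k,l)=(R/2,R)$.

On $\mathcal R_{\rm ext}$, let $m$ be the mean of $u_j$ over $R/2<j\le R$. Let $y=y(X)$ be the splice at $R$ of $(x_j)$ and $(j+m)$. It has the same points as $X$ in $[-R+M,R-M]$. On $\mathcal R$ we have $\|y\|\le M$.

**Lemma 3.** For every Borel function $\Psi$ of configurations with $|\Psi|\le1$,
$$\big|\mathbb E[\Psi(y)-P_K\Psi(y);\ \mathcal R]\big|\le CK/R .$$

*Proof.* By (8) we may replace $\mathcal R$ by $\mathcal R_{\rm ext}$. Condition on the rank of $x_{-K-1}$ among the $n$ points, and on all eigenvalues other than $T(x_i)$, $|i|\le K$. The event that this rank equals $k$ depends only on $\lambda_{k-1},\lambda_k$. So, on $\mathcal R_{\rm ext}$, the conditional law $\mu'$ of the free particles has density proportional to
$$\prod_{i<i'}|T(x_i)-T(x_{i'})|^\beta\prod_i\Big(T'(x_i)\,e^{-\beta nV(T(x_i))/2}\prod_{k\text{ fixed}}|T(x_i)-\lambda_k|^\beta\Big)$$
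on the same simplex as $\mu^K_y$.

Put $\mathcal E(z)=G(z)-\int(z-s)^{-1}d\nu_y(s)$. By (5) the poles and jumps cancel, so $\mathcal E$ is holomorphic near the disc $|z|\le R/2$. Since
$$\lim_{z\to t}\Big(\frac{T'(z)}{T(z)-T(t)}-\frac1{z-t}\Big)=\frac{T''(t)}{2T'(t)},$$
we obtain
$$\partial_{x_i}\log\frac{d\mu'}{d\mu_y^K}=\beta\,\mathcal E(x_i)+\Big(1-\frac\beta2\Big)\frac{T''(x_i)}{T'(x_i)} . \tag{10}$$
The last term is $O(1/R)$.

Let $\mathcal H(s)=\int_0^s(h_y+m)$. By (9), $m=-h_{[R/2,R]}+O(M^2/R)$. Hence (7) gives $\|1_{\mathcal R_{\rm ext}}\mathcal H(s)\|_2\le CR$ for $|s|\le R-M$. The bound extends to all $s$, because beyond this range $h_y+m$ is $O(M)$, and it is periodic with mean zero for $|s|\ge R+6M$.

Two integrations by parts give $\int(z-s)^{-1}d\nu_y=2\int\mathcal H(s)(z-s)^{-3}ds$. Thus
$$\|1_{\mathcal R_{\rm ext}}\mathcal E(z)\|_2\le CR/|\operatorname{Im}z|^2\qquad(|z|=R/2).$$
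Apply Cauchy's formula on this circle to $(1-4z^2/R^2)^2\mathcal E(z)$. On the circle the extra factor has modulus $16|\operatorname{Im}z|^2/R^2$. We obtain
$$\Big\|1_{\mathcal R_{\rm ext}}\sup_{|t|\le R/4}|\mathcal E(t)|\Big\|_2\le C/R .$$
By (10) and (P3), $\mathbb E\big[\|\mu'-\mu_y^K\|_{\rm TV}^2;\mathcal R_{\rm ext}\big]\le CK^2/R^2$. ∎

On $\mathcal R$, let $\bar u$ be the mean of $u_j$ over $K<j\le2K$. With $B_\pm$ the partial sums of $b_j=y_j-j-\bar u$, define
$$Z=\sum_\pm\sum_{d\ge1}\frac{\min(K+d,R)}K\,\omega_d\,|B_\pm(d)| .$$

**Lemma 4.** $\|1_{\mathcal R}Z\|_q\le C_q\log^2(R/K)$.

*Proof.* For $K+d\le R$, (7) and (9) give
$$\|1_{\mathcal R}B_\pm(d)\|_q\le C_q\big(M^2+d+d\,|\log(d/K)|\big).$$
The same bound holds for larger $d$. Indeed, the additional summands equal $m-\bar u$, up to a total error $O(M^2)$, and $\|1_{\mathcal R}(m-\bar u)\|_q\le C_q\log(R/K)$.

Now sum over $d$. The ranges $d\le K$, $K<d\le R$ and $d>R$ contribute $O(1)$, $O(\log^2(R/K))$ and $O(\log(R/K))$ respectively. ∎

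## 4. The flat gas forgets its boundary condition

Fix an arbitrary constant $A\ge1$, and call $y$ *admissible* if $\|y\|\le AM$. In this section $K$ is large, constants depend only on $A$ and $\beta$, and $\mathbb E$ is expectation under $\mu_y^K$ for an admissible $y$. We assume
$$f\in\mathcal A_L,\qquad 10\le\Lambda:=K/L\le K^{1/200}.$$

**Proposition 5.** Let $y,y'$ be admissible. Let $r=K$, or let $r\ge2K$ be an integer such that $y_j=y'_j$ for $K<|j|\le r$. Then
$$|P_Kf(y')-P_Kf(y)|\le C\Lambda^{-\gamma}\big(\mathcal N(y'-y)+K/r\big). \tag{11}$$
Moreover, for $|s|\le M$,
$$|P_Kf(y+s)-P_Kf(y)|\le C\Lambda^{-\gamma}. \tag{12}$$

### 4.1 Rigidity

Apply Lemma 3 to a sufficiently large Gaussian ensemble, with $R=2K^{12}$ and $\Psi=1_{\{\|x\|>M\}}$. Since $\Psi(y)=0$ on $\mathcal R$, there is $y^*$ with $\|y^*\|\le M$ and $\mu^K_{y^*}(\|x\|>M)\le CK^{-11}$.

Every admissible $y$ lies between $y^*-(A+1)M$ and $y^*+(A+1)M$. By (P1), (P2) and the trivial bound $\|x\|\le3K$,
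$$\mu_y^K\big(\|x\|>(A+2)M\big)\le CK^{-11},\qquad \mathbb E(1+\|x\|)^4\le CM^4. \tag{13}$$

### 4.2 The loop equation

For a function $w$ define
$$\partial_w=\sum_jw(x_j)\partial_{x_j},\qquad \ell(w)=\mathbb E\,\partial_wf .$$
The linear functional $\ell$ depends only on the restriction of $w$ to $(-L,L)$. For compactly supported $w$ put
$$Hw(s)={\rm p.v.}\!\int\frac{w(t)}{t-s}\,dt,\qquad W(w)=\beta\int Hw\,d\nu_x=-\beta\int(Hw)'h_x,$$
$$\sigma(w)=-\beta\int w\,(Hw)'=\frac\beta2\int|\xi|\,|\hat w(\xi)|^2d\xi,\qquad\hat w(\xi)=\int w(t)e^{-\mathrm i\xi t}dt .$$

Let $w$ be smooth and supported in $|t|\le K-\sqrt K$. Its flow preserves the simplex of free particles. Changing variables along the flow gives, for smooth $\Psi$,
$$\mathbb E\,\partial_w\Psi=-\mathbb E[\Psi\,\mathsf D(w)],\qquad \mathsf D(w)=\sum_iw'(x_i)+\beta\sum_i\sum_{j\ne i}\frac{w(x_i)}{x_i-x_j}. \tag{14}$$
Let $\mathsf k(s,t)=(w(s)-w(t))/(s-t)$. Symmetrizing the double sum and writing $\sum\delta_{x_j}=dt+\nu_x$ gives
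$$\mathsf D(w)=W(w)+\Big(1-\frac\beta2\Big)\int w'\,d\nu_x+\frac\beta2\iint\mathsf k\,d\nu_x\,d\nu_x .$$

We have $\int|w''|+\iint|\partial_s\partial_t\mathsf k|\le CK^2\|w'''\|_\infty$. For the double integral, use $|\partial_s\partial_t\mathsf k|\le\|w'''\|_\infty$ on $[-2K,2K]^2$. Outside this square use $\mathsf k=w(s)/(s-t)$ for $|t|>2K$, and symmetry. Integrating by parts therefore yields
$$|\mathsf D(w)-W(w)|\le C(1+\|x\|)^2K^2\|w'''\|_\infty. \tag{15}$$

**Lemma 6.** Let $w$ be smooth and supported in $[-K/2,K/2]$, with $|w^{(k)}|\le CL^{-k}$ for $0\le k\le3$. Then
$$\|\mathsf D(w)-W(w)\|_2+\|\partial_wW(w)+\sigma(w)\|_2\le CK^{-1/2},\qquad \mathbb EW(w)^2\le C(1+\sigma(w)). \tag{16}$$
Consequently, for every $v$ that is smooth on $[-2L,2L]$,
$$|\ell(v)|\le C\max_{0\le k\le3}L^k\sup_{[-2L,2L]}|v^{(k)}|. \tag{17}$$

*Proof.* By (13) and (15), the first norm is at most $CM^2\Lambda^3/K$.

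Next, $\partial_wW(w)+\sigma(w)=\beta\int w(Hw)'\,d\nu_x$. Since $H$ is bounded on $L^2(\mathbb R)$, we have $\int|(w(Hw)')'|\le CK/L^2$. So the second norm is at most $CM\Lambda^2/K$.

Taking $\Psi=W(w)$ in (14) now gives $\mathbb EW^2\le\sigma+CK^{-1/2}(1+\|W\|_2)$. This proves (16).

For (17), normalize the maximum to be $1$ and take $w=\theta(\cdot/L)v$. Then $\sigma(w)\le C$ by scale invariance, and $|\ell(v)|=|\mathbb E f\mathsf D(w)|\le C$. ∎

Put $\bar K=K+\sqrt K$. All free particles lie in $[-\bar K,\bar K]$.

**Lemma 7.** Let $v(t)=\psi(t)\sqrt{(1-t^2/\bar K^2)_+}$, where $\psi$ is smooth and $|\psi^{(k)}|\le K^{-3k/4}$ on $[-\bar K,\bar K]$ for $0\le k\le3$. Then
$$|\mathbb E[fW(v)]+\ell(v)|+|\mathbb EW(v)|\le CM^2K^{-1/8}.$$

*Proof.* Let $s_0=K^{3/4}$. Multiply $v$ by a smooth cutoff that equals $1$ for $|t|\le\bar K-2s_0$ and $0$ for $|t|\ge\bar K-s_0$. The result $w$ satisfies $\ell(w)=\ell(v)$ and $\|w'''\|_\infty\le Cs_0^{-3}$. By (15), $\mathbb E|\mathsf D(w)-W(w)|\le CM^2K^{-1/4}$.

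The difference $v-w$ consists of two pieces. Each piece $g$ is supported in an interval of length $2s_0$, on which $|g'(t)|\le C(K(\bar K-|t|))^{-1/2}$.

Within distance $s_0$ of that interval, Hölder's inequality and the boundedness of $H$ on $L^{3/2}(\mathbb R)$ bound $\int|(Hg)'|$ by
$$Cs_0^{1/3}\|g'\|_{L^{3/2}}\le C\sqrt{s_0/K}.$$
The rest of the line contributes at most $Cs_0^{-1}\int|g|\le C\sqrt{s_0/K}$.

Hence $\mathbb E|W(v)-W(w)|\le CMK^{-1/8}$. Now apply (14) with $\Psi=f$ and with $\Psi=1$. ∎

We shall use the classical formula
$$v_0(t)=\tfrac1\pi\sqrt{(\bar K^2-t^2)_+},\qquad Hv_0(s)=-s+\operatorname{sgn}(s)\sqrt{(s^2-\bar K^2)_+}. \tag{18}$$

### 4.3 Particles near the boundary

For $|j|>K$ put $d_j=|j|-K$. Differentiating the density gives
$$\partial_{y_j}P_Kf(y)=\operatorname{Cov}(f,Y_j),\qquad Y_j=\beta\sum_{|i|\le K}\frac1{y_j-x_i}. \tag{19}$$
There is no boundary term when $d_j=1$, because the density vanishes on the boundary of the simplex and has an integrable gradient.

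**Lemma 8.** For every $f\in\mathcal A_{K/2}$ and every admissible $y$, we have $|\partial_{y_j}P_Kf(y)|\le CM^3/d_j$.

*Proof.* By symmetry take $j>K$. If $d_j\ge2AM+2$, then $y_j-x_i\ge1$, and so $j-i\le(1+2\|x\|)(y_j-x_i)$. Hence
$$\mathbb E\Big|Y_j-\beta\sum_{|i|\le K}\frac1{j-i}\Big|\le CM^2\sum_{|i|\le K}\frac1{(j-i)^2}\le\frac{CM^2}{d_j}.$$

For smaller $d_j$ we have $0\le Y_j\le Y_{K+1}$, so it suffices to show $\mathbb EY_{K+1}\le CM^2$. Let $w(t)=(t-y_{K+1}+1)_+$. Integration by parts on the simplex gives, with $i,i'$ running over free indices,
$$\beta\,\mathbb E\sum_iw(x_i)\sum_{l>K}\Big(\frac1{y_l-x_i}-\frac1{x_i-y_{-l}}\Big)=\mathbb E\Big[\sum_iw'(x_i)+\beta\sum_{i<i'}\frac{w(x_i)-w(x_{i'})}{x_i-x_{i'}}\Big].$$
At most $2\|x\|+2$ free particles have $w(x_i)>0$. Also, for every $t$,
$$\sum_i\min(1,|t-x_i|^{-1})\le C(\|x\|+\log K).$$
So the right side of the identity is at most $CM^2$.

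If $w(x_i)>0$, then $2x_i\ge y_l+y_{-l}$ for all $l$, so every term on the left is nonnegative. Keeping only $l=K+1$ gives $\mathbb E\sum_iw(x_i)/(y_{K+1}-x_i)\le CM^2$. Finally,
$$\frac{1-w(x_i)}{y_{K+1}-x_i}=\min\big(1,(y_{K+1}-x_i)^{-1}\big),$$
and the sum of these terms has expectation at most $CM$. ∎

Put $D=\lceil K^{11/12}\rceil$.

**Lemma 9.** If admissible $y,y'$ agree for $|j|>K+2D$, then $|P_Kf(y)-P_Kf(y')|\le CK^{-1/30}$.

*Proof.* Comparing both with $y\vee y'$, we may assume $y\le y'$. Take a coupling with $x\le x'$. By (18),
$$W(v_0)(x')-W(v_0)(x)=-\beta\sum_j(x'_j-x_j)+O(M\sqrt{KD}).$$
Indeed, the square-root term in (18) vanishes at free particles and has variation $O(\sqrt{KD})$ on $|s|\le K+3D$. Moreover, each real number lies in $O(M)$ of the intervals $[y_j,y'_j]$.

By Lemma 7, both terms on the left have expectation $O(M^2K^{7/8})$. Therefore
$$\mathbb E\sum_j(x_j'-x_j)\le CM^2K^{23/24}.$$

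For an integer $k\in[K/2,K]$, apply Lemma 8 with $k$ in place of $K$, and a larger $A$, along the segment from $x$ to $x'$. By (P1) and (13),
$$|P_Kf(y)-P_Kf(y')|\le\mathbb E|P_kf(x)-P_kf(x')|\le CM^3\,\mathbb E\sum_{|j|>k}\frac{x_j'-x_j}{|j|-k}+CK^{-11}.$$
Averaging over $k$ gives the bound $CM^5K^{-1/24}\log K\le CK^{-1/30}$. ∎

### 4.4 The response to the boundary condition

Let $\tau$ be the supremum of $|\ell(1)|$ over admissible $y$ and $f\in\mathcal A_L$. It measures sensitivity to translations. By (17), $\tau\le C$.

**Lemma 10.** With $y,y',r$ as in Proposition 5 and $b=y'-y$,
$$|P_Kf(y')-P_Kf(y)|\le C(\tau+\Lambda^{-1})\,\mathcal N(b)+CK^{-1/30}\,K/r .$$

*Proof.* For $|\xi|>\bar K$ let
$$p_\xi(t)=\frac{v_0(t)}{\sqrt{\xi^2-\bar K^2}\;|\xi-t|}.$$
This is the Poisson kernel of the Cauchy process in $[-\bar K,\bar K]$. Partial fractions and (18) give $Hp_\xi(s)={\rm const}-(\xi-s)^{-1}$ for $|s|\le\bar K$.

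So for $d_j>D$, the quantity $Y_j+W(p_{y_j})$ does not depend on the free particles. Lemma 7 applies to $c\,d_j^2K^{-1}p_{y_j}$ for a small constant $c$. Together with (19), it gives
$$\partial_{y_j}P_Kf=\ell(p_{y_j})+O\big(M^2K^{7/8}d_j^{-2}\big)\qquad(d_j>D). \tag{20}$$

Suppose $d\ge D$ and $|\xi|-K\in[d/2,2d]$. Then $|\partial_t^k\partial_\xi p_\xi(t)|\le C\omega_dK^{-k}$ for $|t|\le K/2$ and $k\le3$. Split $\partial_\xi p_\xi$ into its value at $t=0$ and a remainder, and apply (17) to the remainder. This gives
$$|\partial_\xi\,\ell(p_\xi)|\le C(\tau+\Lambda^{-1})\,\omega_d. \tag{21}$$

First suppose that $b_j=0$ for $1\le d_j\le d_0$, where $d_0\ge D$. Along the segment from $y$ to $y'$, the derivative of $P_Kf$ is $\sum_jb_j\partial_{y_j}P_Kf$. Termwise differentiation is valid because $Y_j-\beta(2K+1)/y_j=O_K(j^{-2})$.

Use (20), and then use (21) to replace $p_{y_j}$ by $p_j$. The derivative equals
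$$\sum_{d_j>d_0}b_j\,\ell(p_j)+O\Big(M^3K^{7/8}/d_0+M^2\sum_{d>d_0}\omega_d\Big).$$
The error is $O(M^3K^{7/8}/d_0)$. Since $\ell(p_j)=O_K(j^{-2})$, we may sum by parts. By (21), the main term is then at most $C(\tau+\Lambda^{-1})\mathcal N(b)$ in absolute value. Taking $d_0=r-K$ proves the case $r\ge2K$.

For $r=K$, let $y''$ be the splice at $K+D$ of $y$ and $y'$. Lemma 9 compares $y''$ with $y'$. The preceding argument with $d_0=D$ compares $y$ with $y''$, with error $O(M^3K^{-1/24})$. The partial sums of $y''-y$ vanish for $d\le D$ and differ from those of $b$ by $O(MD)$. So
$$\mathcal N(y''-y)\le\mathcal N(b)+CM\sqrt{D/K}\le\mathcal N(b)+CK^{-1/30},$$
which completes the proof. ∎

### 4.5 The response to translations

**Lemma 11.** We have $\tau\le C\Lambda^{-\gamma}$, and (12) holds.

*Proof.* We may assume that $\Lambda$ exceeds a large constant. For $|s|\le L$, the function $f_s(x)=f(x+s)$ belongs to $\mathcal A_{2L}$. Put $F(s)=\mathbb Ef_s=P_Kf(y+s)$, so that $F'(0)=\ell(1)$.

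*Step 1: $F$ is almost periodic.* Let $x_j^+=x_{j-1}+1$. Since $f$ ignores labels, $f_{s+1}(x)=f_s(x^+)$. By (P1),
$$F(s+1)-F(s)=\mathbb E\big[P_{K-1}f_s(x^+)-P_{K-1}f_s(x)\big].$$
The partial sums of $x^+-x$ telescope and are at most $2\|x\|$ in absolute value. So $\mathcal N(x^+-x)\le C\|x\|K^{-1/2}$. Apply Lemma 10 with $(K-1,2L)$ in place of $(K,L)$, using only $\tau\le C$. With (13), this gives
$$|F(s+1)-F(s)|\le CK^{-1/30}\qquad(|s|\le L). \tag{22}$$

*Step 2: a logarithmic cutoff.* Put $\alpha=\log(K/8L)$ and
$$\chi(t)=\frac1\alpha\int_{2L}^{K/4}\theta(t/r)\,\frac{dr}r .$$
This function equals $1$ on $[-2L,2L]$ and satisfies the hypotheses of Lemma 6. For $\xi>0$,
$$\hat\chi(\xi)=\frac{\Theta(K\xi/4)-\Theta(2L\xi)}{\alpha\xi},\qquad \Theta(u)=\int_0^u\hat\theta .$$
Here $\Theta(u)=O(u)$ near $0$, and $\Theta(u)=\pi+O(1/u)$ at infinity. Hence $\sigma:=\sigma(\chi)=\beta(\pi^2\alpha+O(1))/\alpha^2$. Equivalently,
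$$2\pi^2/\sigma=(2/\beta)\log\Lambda+O(1). \tag{23}$$

Write $W=W(\chi)$, and note that $\partial_\chi f_s=\partial_sf_s$. By (14) and (16), $F'(s)=-\mathbb E[f_sW]+O(K^{-1/2})$ and
$$\partial_s\mathbb E[f_sW]=-\mathbb E\big[f_s\,(W\mathsf D(\chi)+\partial_\chi W)\big]=O(1).$$
Thus
$$|F'(s)-F'(0)|\le C(|s|+K^{-1/2}). \tag{24}$$

*Step 3: Fourier coefficients.* Let $\mathcal F(s,t)=\mathbb E[f_se^{-\mathrm itW}]$, so that $|\mathcal F|\le1$. Apply (14) to $\Psi=f_se^{-\mathrm itW}$ and use (16). This gives
$$\partial_t\mathcal F=\mathrm i\,\partial_s\mathcal F-\sigma t\,\mathcal F+O\big((1+|t|)K^{-1/2}\big).$$
Put $S=\lceil K^{1/60}\rceil$ and $c_k(t)=S^{-1}\int_0^S\mathcal F(s,t)e^{-2\pi\mathrm iks}ds$. Integrate by parts in $s$. Uniformly in $k\in\mathbb Z$ and $|t|\le2\pi/\sigma=O(\log K)$, we get
$$c_k'(t)=-(2\pi k+\sigma t)\,c_k(t)+O(1/S).$$
For $k\ne0$, integrate from $0$ to $-2\pi\operatorname{sgn}(k)/\sigma$. The integrating factor $e^{2\pi kt+\sigma t^2/2}$ is at most $1$ on this interval. At the far endpoint it is at most $e^{-2\pi^2|k|/\sigma}$. Therefore
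$$|c_k(0)|\le e^{-2\pi^2|k|/\sigma}+CS^{-1}\log K. \tag{25}$$

*Step 4: conclusion.* Let $\{s\}$ be the fractional part of $s$. The numbers $c_k(0)$ are the Fourier coefficients of the 1-periodic function
$$\bar F(s)=S^{-1}\sum_{l=0}^{S-1}F(\{s\}+l).$$
By (22), $|F-\bar F|\le CSK^{-1/30}$ on $[-1,1]$.

Let $\varrho_\eta$ be a standard smooth mollifier of width $\eta=K^{-1/180}$. By (23)–(25),
$$\begin{aligned}|F'(0)|&\le|(\varrho_\eta*\bar F)'(0)|+C\eta+C\eta^{-1}SK^{-1/30}\\&\le C\Lambda^{-2/\beta}+C\eta^{-2}S^{-1}\log K+CK^{-1/180}\\&\le C\Lambda^{-2/\beta}+CK^{-1/200}\ \le\ C\Lambda^{-\gamma}.\end{aligned}$$
This bounds $\tau$.

Applied to $y+s$, with $A+1$ in place of $A$, the same estimate bounds $F'$ on $[0,1]$. For $|s|\le M$, (22) gives $|F(s)-F(\{s\})|\le CMK^{-1/30}\le C\Lambda^{-1}$. This proves (12). ∎

Since $K^{-1/30}\le\Lambda^{-\gamma}$, Lemmas 10 and 11 prove Proposition 5.

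## 5. Proof of Theorem 1

Put $\varepsilon=(\gamma-a)/2$. We may assume that $N$ is large. Take an even integer $R\asymp N$ as in Section 3, and let $X=X_{n,E}$.

Let $X'$ be the unfolded Gaussian ensemble at energy $0$, of any size $n'$ large enough that Section 3 applies with the same $R$. Write $\Delta(L)=d_L(X,X')$. All constants below are independent of $n'$.

Fix $L_0\in[R^\varepsilon,R]$ and set
$$Q=R/L_0,\qquad\Lambda_*=Q^{\varepsilon/400},\qquad\delta=\varepsilon^2/1000 .$$
We will show that
$$\Delta(L_0)\le CQ^{-\gamma+\varepsilon}. \tag{26}$$
We may assume that $Q$ is large. Note that $Q^\delta\le\Lambda_*^\gamma$.

**One step.** Let $L\ge L_0$ satisfy $\Lambda_*L\le R/20$, and put $K=\lceil\Lambda_*L\rceil$. Then $R^\varepsilon\le K\le R/10$ and $10\le K/L\le K^{1/200}$. For $f\in\mathcal A_L$ define
$$\mathcal G=\mathcal R\cap\{Z\le Q^\delta\},\qquad g(X)=P_Kf(y(X))\ \text{ on }\mathcal G .$$
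The set $\mathcal G$ and the function $g$ are defined in terms of the unlabelled point set, by the same rule for both ensembles.

By (8) and Lemma 4 with large $q$, we have $\mathbb P(X\notin\mathcal G)\le C/Q\le CK/R$. So Lemma 3 gives
$$\big|\mathbb Ef(X)-\mathbb E[g(X);\,X\in\mathcal G]\big|\le CK/R. \tag{27}$$
The same two bounds hold for $X'$.

Choose $k_*$ with $R/2<2^{k_*}K\le R$. Put $e_k=CQ^\delta\Lambda_*^{-\gamma}2^{-k}$, with $C$ large. Consider two point sets in $\mathcal G$, with associated data $(y,\bar u,Z)$ and $(y',\bar u',Z')$.

- Their $g$-values differ by at most $e_1$. Indeed, (12) lets us replace $y,y'$ by $y-\bar u$ and $y'-\bar u'$. Then (11) applies with $r=K$ and $\mathcal N\le Z+Z'$.
- If they agree on $(-2^kK,2^kK)$, where $2\le k\le k_*$, their $g$-values differ by at most $e_k$. Indeed, their labels agree, $\bar u=\bar u'$, and $y_j=y'_j$ for $|j|\le r:=2^{k-1}K$. So $\mathcal N(y'-y)\le(K/r)(Z+Z')$, and (11) applies.

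Let $\mathbb Q$ be the average of the laws of $X$ and $X'$, conditioned on $\mathcal G$. Let $g_1=\mathbb E_{\mathbb Q}\,g$. For $2\le k\le k_*$, let $g_k$ be the $\mathbb Q$-conditional expectation of $g$ given the points in $(-2^kK,2^kK)$.

The two observations give $|g-g_k|\le e_k$, $\mathbb Q$-almost surely. So $g_k-g_{k-1}$ has a version $\tilde g_k$ that depends only on the points in $(-2^kK,2^kK)$ and is everywhere bounded by $3e_k$.

The function $g_1+\sum_{k=2}^{k_*}\tilde g_k$ is bounded by $C$. On $\mathcal G$ it differs from $g$ by at most $e_{k_*}\le CK/R$, almost surely under both laws. With (27), and taking the supremum over $f$, we obtain
$$\Delta(L)\le C\frac KR+CQ^\delta\Lambda_*^{-\gamma}\sum_{k=2}^{k_*}2^{-k}\Delta(2^kK). \tag{28}$$

**Iteration.** Let $\Gamma(L)=\sup_{L\le r\le R}(R/r)^\gamma\Delta(r)$, with $\Gamma(L)=0$ for $L>R$. If $\Lambda_*r>R/20$, then trivially $(R/r)^\gamma\Delta(r)\le40\Lambda_*$. For the other values of $r$, use (28) together with $\gamma\le1$ and $k_*\le C\log Q$. This gives
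$$\Gamma(L)\le C\Lambda_*+CQ^\delta(\log Q)\,\Gamma(\Lambda_*L)\qquad(L\ge L_0).$$
After $\lfloor400/\varepsilon\rfloor+1$ iterations the argument of $\Gamma$ exceeds $R$. Hence
$$\Gamma(L_0)\le C\Lambda_*(Q^\delta\log Q)^{400/\varepsilon+1}\le CQ^\varepsilon,$$
which is (26).

For $1\le L<R^\varepsilon$ we have $\Delta(L)\le\Delta(R^\varepsilon)\le CR^{-(1-\varepsilon)(\gamma-\varepsilon)}\le CR^{-a}$. So $\Delta(L)\le C(L/R)^a$ for all $L\ge1$.

Functions in $\mathcal A_L$ are bounded and vaguely continuous. Letting $n'\to\infty$ and using [VV1] proves (1).

**Linear scaling.** It suffices to prove
$$d_L(X,X^{\rm lin}_{n,E})\le CL^2/N\qquad(R^\varepsilon\le L\le c\sqrt N). \tag{29}$$
Larger $L$ are trivial. Smaller $L$ follow by monotonicity, since $R^{2\varepsilon}/N\le CN^{-a}$.

The holomorphic map $\Phi(z)=n\rho(E)(T(z)-E)$ satisfies $|\Phi(z)-z|\le C|z|^2/N$. So $w(t)=\theta(t/2L)(\Phi(t)-t)$ satisfies $|w^{(k)}|\le C_kL^{2-k}/N$. For small $c$ and $s\in[0,1]$, the map $\Phi_s={\rm id}+sw$ is a diffeomorphism.

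For $f\in\mathcal A_L$, let $f^s(X)=f(\Phi_sX)$. Then $f^s\in\mathcal A_{2L}$, and
$$f^0=f,\qquad f^1(X)=f(X^{\rm lin}_{n,E}),\qquad\partial_sf^s=\partial_{w/\Phi_s'}f^s .$$
Take $K=\lceil20L\rceil$. By (17), $|P_K(f^1-f^0)(y)|\le CL^2/N$ whenever $\|y\|\le M$. Lemma 3 and (8) now give (29), and hence (2). ∎

## 6. Proof of Theorem 2

We use Johansson's central limit theorem [J] for the Gaussian ensemble. If $\varphi$ is smooth and $\varphi'$ has compact support, then $\sum_k\varphi(\lambda_k)-n\int\varphi\rho$ converges in law to a Gaussian with mean
$$\mathfrak m(\varphi)=\Big(\frac2\beta-1\Big)\Big[\frac{\varphi(2)+\varphi(-2)}4-\frac1{2\pi}\int_{-2}^2\frac{\varphi(t)\,dt}{\sqrt{4-t^2}}\Big]$$
and variance
$$\mathfrak s(\varphi)=\frac1{2\beta}\sum_{k\ge1}ka_k^2,\qquad a_k=\frac2\pi\int_0^\pi\varphi(2\cos\vartheta)\cos k\vartheta\,d\vartheta .$$
By [VV1] and Fatou's lemma, (6) also holds for Sine$_\beta$, on every interval.

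**Proof of (i).** Let $\phi$ increase smoothly from $0$ to $1$, with $\phi'$ even and supported in $(-1,1)$. With $L=\varepsilon n$, set
$$f(X)=\exp\Big(2\pi\mathrm i\sum_{x\in X\cap(-L,L)}\phi(x/L)\Big).$$
Points outside the window would contribute integers to the sum. Hence
$$f(X_{n,0})=\exp\Big(2\pi\mathrm i\sum_k\varphi(\lambda_k)\Big),\qquad\varphi(\lambda)=\phi\Big(\varepsilon^{-1}\int_0^\lambda\rho\Big).$$
So $|\mathbb Ef(X_{n,0})|\to e^{-2\pi^2\mathfrak s(\varphi)}$.

The function $\zeta(\vartheta)=-\frac d{d\vartheta}\varphi(2\cos\vartheta)$ is a probability density on $(0,\pi)$. It is symmetric about $\pi/2$ and satisfies $\int|\zeta'|\le C/\varepsilon$. We have $a_k=\frac2{\pi k}\int\zeta(\vartheta)\sin k\vartheta\,d\vartheta$. Thus $a_k=0$ for even $k$, and $|a_k|\le\frac2{\pi k}\min\big(1,\frac C{k\varepsilon}\big)$ for odd $k$. Therefore
$$\mathfrak s(\varphi)\le\frac{\log(1/\varepsilon)}{\beta\pi^2}+C,\qquad \lim_n|\mathbb Ef(X_{n,0})|\ge c\,\varepsilon^{2/\beta}.$$

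Now let $X$ be Sine$_\beta$. Then
$$\frac{f(X+\frac12)}{f(X)}=\exp\Big(2\pi\mathrm i\int\phi_L\,dX\Big),\qquad\phi_L(t)=\phi\Big(\frac{t+1/2}L\Big)-\phi\Big(\frac tL\Big).$$
Here $\int\phi_L=\frac12$ and $L\int|\phi_L''|=O(1/L)$. By (6), the ratio tends to $-1$ in probability. Stationarity gives $\mathbb Ef(X)=-\mathbb Ef(X)+o(1)$, so $\mathbb Ef(X)\to0$. This proves (i).

**Proof of (ii).** Let $\psi\in C_c^\infty(-1,1)$ be a probability density. Put $\psi_n(t)=\psi(4t/n)$ and $\nu=X_{n,0}-dt$. Since $\int_0^1\rho>\frac14$, the support of $\psi_n$ corresponds to energies in $(-1,1)$.

By (6) and a partition of unity, $\int\psi_n\,d\nu$ is bounded in $L^2$, and $\int(\psi_n*\psi-\psi_n)\,d\nu\to0$ in $L^2$. Apply the central limit theorem with $\varphi(\lambda)=\psi(4\int_0^\lambda\rho)$. Since $\beta\neq2$, it gives
$$\int\psi_n(s)\ \mathbb E\Big[\int\psi(t-s)\,d\nu(t)\Big]\,ds\longrightarrow\mathfrak m(\varphi)\ne0 .$$

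The processes $X_{n,E}$ are translates of $X_{n,0}$. So for each large $n$ there is $E\in[-1,1]$ such that $Y(X)=\int\psi\,dX-1$ satisfies $|\mathbb EY(X_{n,E})|\ge c/n$.

Under Sine$_\beta$, $Y$ has mean zero. By (6), all moments of $Y$ are bounded under both laws, uniformly in $n$ and $E$. Hölder's inequality gives
$$c/n\le C_q\,d_1(X_{n,E},{\rm Sine}_\beta)^{1-1/q}.$$
Choosing $q$ with $q/(q-1)<a$ proves (ii).

Finally, (i) rules out $a>2/\beta$ in (1) for every $\beta$, and (ii) rules out $a>1$ when $\beta<2$. ∎
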